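\documentclass[a4paper,12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Large gaps between zeros of $L$-functions of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11M26; Secondary: 11F66, 11R42}


\begin{abstract}
By a theorem of Selberg and Fujii, the gaps between the ordinates of the zeros of $\zeta(s)$ often exceed their average by a fixed factor. The proof needs a zero-density estimate close to the critical line, which is not available for $L$-functions of degree three or more. We prove unconditionally that for every cuspidal $L$-function on $GL(d)$ over $\mathbb Q$, the gaps longer than $1+1/(6d)$ times the average cover a positive proportion of $[T,2T]$. All nontrivial zeros are counted, on or off the line. For the Dedekind zeta function of any number field of degree $d$ the same holds with every factor below $1+1/(13d)$. For $\zeta(s)$, a positive proportion of the gaps exceed $7/6$ times the average. The proof compares the first four moments of a Hermitian operator, formed from the zeros, with an upper bound for its positive eigenvalues.
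\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
Without the Riemann Hypothesis (RH), very little is known about long gaps between zeros of $L$-functions. Let $L(s)$ have degree $d$, and let $0<\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of its nontrivial zeros $\rho=\beta+i\gamma$, counted with multiplicity. Put
\begin{equation}\label{eq:1.1}
g_n=(\gamma_{n+1}-\gamma_n)\,\frac{d\log\gamma_n}{2\pi},
\qquad \lambda_L=\limsup_{n\to\infty}g_n .
\end{equation}
The numbers $g_n$ have mean value one, so that $\lambda_L\ge1$. One expects that $\lambda_L=\infty$. For primitive $L$-functions of degree $d\ge3$, even the inequality $\lambda_L>1$ has, to our knowledge, remained open.

In 1946 Selberg \cite{Se46} announced that $\lambda_\zeta>1$; see Fujii \cite{Fu75} and the proof by Heath-Brown in \cite[\S9.26]{Ti86}. Simoni\v c, Trudgian and Turnage-Butterbaugh \cite{STT22} made that proof explicit. Their lower bound for $\lambda_\zeta-1$ is smaller than $10^{-10^{12}}$, and they computed that their argument would stop at $1.1286\ldots$ even if its error terms were absent. A quantitative improvement of their result is due to Zhao \cite{Zh26}. Selberg's method rests on his density theorem for zeros near the line $\sigma=1/2$. That theorem has an analog in degree two, cf.\ Luo \cite{Lu95}, but none is known for cusp forms of higher degree.

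Much larger constants are available under RH. Montgomery and Odlyzko \cite{MO84} obtained $\lambda_\zeta>1.97$, Bui and Milinovich \cite{BM18} reached $3.18$, and Durkan and Pearce-Crump \cite{DP26} have now reached $3.63$. The method of Hall \cite{Ha05}, which was applied to $GL(2)$ by Barrett et al.\ \cite{Ba15}, gives long gaps between zeros {\it on} the critical line unconditionally. It does not exclude that these gaps contain ordinates of other zeros.

Zeros off the line come in pairs $\rho$, $1-\overline\rho$ with a common ordinate. They are therefore helpful if one looks for small gaps, but they may fill up the large ones. Moreover, a few of them can dominate an explicit formula. We will control them by an observation that goes back to Bombieri \cite{Bo00}: in Weil's Hermitian form, such a pair accounts for one positive and one negative direction, however far it is from the line. In the paper of Alp\"oge and Furman \cite{AF26} this fact is combined with Montgomery's second moment \cite{Mo73} to show that two thirds of the zeros of $\zeta(s)$ are simple and on the line. For subsequent unconditional work on isolated zeros and on small gaps, see Lamzouri \cite{La26a}, \cite{La26b}. Here we use the same fact together with the third and fourth moments, and with an identity that expresses the form in terms of intervals centered at the ordinates. We need not know that any zero of $L(s)$ lies on the critical line.

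\medskip\noindent{\scshape The class of $L$-functions.}
We make three assumptions.

\smallskip
(L1) For $\sigma={\rm Re}\,s>1$ there is an absolutely convergent product
$L(s)=\prod_p\prod_{j=1}^d(1-\alpha_j(p)p^{-s})^{-1}$, where $|\alpha_j(p)|\le p^\theta$ for some $\theta<1/2$. We write $-L'(s)/L(s)=\sum b(n)n^{-s}$.

\smallskip
(L2) There is a factor $\Gamma_L(s)=Q^s\prod_{j=1}^d\Gamma\{(s+\xi_j)/2\}$, with $Q>0$ and $\xi_j\in\mathbb C$, such that $\Phi=\Gamma_LL$ becomes an entire function of order one after multiplication by a polynomial, and $\Phi(s)=\epsilon\,\overline{\Phi(1-\overline s)}$ with $|\epsilon|=1$.

\smallskip
(L3) For some constant $n_L\ge1$,
\begin{equation}\label{eq:1.2}
\sum_{n\le x}\frac{|b(n)|^2}{n}\sim\frac{n_L}{2}\log^2x\qquad(x\to\infty).
\end{equation}

The nontrivial zeros are the zeros of $\Phi$. The following consequences are standard; cf.\ \cite[\S5.3]{IK04}. The number of zeros with $T<\gamma\le2T$ is asymptotic to $(d/2\pi)T\log T$. For large $t$ there are $O(\log t)$ ordinates in $[t,t+1]$, and this interval contains a point $t'$ such that $(\Phi'/\Phi)(\sigma+it')\ll\log^2t$ for $-1/2\le\sigma\le3/2$.

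\begin{proposition}\label{prop:1.1}
Conditions {\rm(L1)--(L3)} hold with $n_L=1$ for the $L$-function of every unitary cuspidal automorphic representation $\pi$ of $GL(d)$ over $\mathbb Q$. They also hold, with some $n_L\ge1$, for the Dedekind zeta function of every number field of degree $d$.
\end{proposition}

\begin{proof}
For (L1) and (L2) in the cuspidal case see Rudnick and Sarnak \cite[\S2 and Appendix]{RS96}. Write $b(p^j)=a_\pi(p^j)\log p$. The finitely many ramified primes contribute $O(1)$ to (\ref{eq:1.2}) and may be omitted. The unramified part of $L(s,\pi\times\tilde\pi)$ has a simple pole at $s=1$, hence
$\sum\Lambda(n)|a_\pi(n)|^2n^{-s}\sim1/(s-1)$ as $s\searrow1$. The Tauberian theorem of Hardy, Littlewood and Karamata gives
$$\sum_{n\le x}\Lambda(n)|a_\pi(n)|^2/n\sim\log x.$$
For each $j\ge2$ one has $\sum_p|b(p^j)|^2p^{-j}<\infty$. This is Hypothesis H of \cite{RS96}, which has been proved for all $d$ by Jiang \cite{Ji25}. By (L1) the sum over all sufficiently large $j$ converges as well. Thus only the primes matter, and (\ref{eq:1.2}) follows by partial summation.

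For a Dedekind zeta function (L1) and (L2) are classical, with $\theta=0$. At an unramified prime, $b(p)/\log p$ is the number of embeddings of the field that are fixed by the Frobenius element. Chebotarev's theorem gives (L3), where $n_L$ is the number of Galois orbits of ordered pairs of embeddings.
\end{proof}

\section{Operators formed from the zeros}\label{sec:2}
We fix numbers $h$ and $\eta$ with $1\le h<2d$ and $0<\eta<1/2$, and let $T\to\infty$. Implied constants may depend on $L$, $h$, $\eta$, and on an arbitrarily small $\eps>0$. Set
\begin{equation}\label{eq:2.1}
\begin{gathered}
J=(T,2T],\qquad \ell=\frac{2\pi}{d\log T},\qquad \delta=h\ell,\\
X=T^\eta,\qquad A=\log X,\qquad M=\frac{TA}{2\pi}.
\end{gathered}
\end{equation}
Thus $\ell$ is the mean spacing, and the number $N$ of zeros with $\gamma\in J$ satisfies $N\sim T/\ell$. Our object is the set
\begin{equation}\label{eq:2.2}
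E(T,h)=\{t\in J:\ |t-\gamma|>\delta/2\ \mbox{for every ordinate}\ \gamma\}.
\end{equation}
Its points are the centers of the intervals of $h$ mean spacings that contain no ordinate.

We work in $L^2[-A/2,A/2]$ with the measure $du/A$. For a continuous function $F$ on $[-A,A]$ with $F(-w)=\overline{F(w)}$, define
$$\Op[F]f(u)=\frac1A\int_{-A/2}^{A/2}F(u-v)f(v)\,dv.$$
This operator is self-adjoint. If $\|\cdot\|_k$ denotes the Schatten norm, that is, the $\ell^k$ norm of the sequence of eigenvalues, then
\begin{equation}\label{eq:2.3}
\|\Op[F]\|_k\le\|\Op[F]\|_2\le\sup|F|\qquad(k\ge2).
\end{equation}
For real $t$, the operator $\Pi_t=\Op[e^{itw}]$ is the orthogonal projection onto the unit vector $e^{itu}$. Plancherel's theorem shows that $\int_{\mathbb R}\Pi_t\,dt$ is $2\pi/A$ times the identity. The zeros enter through
\begin{equation}\label{eq:2.4}
Z(w)=\sum_{\gamma\in J}e^{(\rho-1/2)w},\qquad G=\Op[Z].
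\end{equation}
The relation $Z(-w)=\overline{Z(w)}$ follows from the symmetry $\rho\mapsto1-\overline\rho$. The operator $G$ has finite rank and trace $N$.

\medskip\noindent{\scshape Points and intervals.}
Since $\delta A/2=\pi h\eta/d<\pi$, the function
$$\omega(w)=\frac{\delta w/2}{\sin(\delta w/2)}$$
is continuous on $[-A,A]$. Put $\Psi_t=\Op[\omega(w)e^{itw}]$. Integration of $e^{itw}$ gives the exact identity
\begin{equation}\label{eq:2.5}
\Pi_\gamma=\frac1\delta\int_{\gamma-\delta/2}^{\gamma+\delta/2}\Psi_t\,dt .
\end{equation}
The operators $\Psi_t$ are not positive, but their negative part is small. To measure it we set
\begin{equation}\label{eq:2.6}
z_0=\frac{\pi h}{2d},\qquad \kappa=\frac16\Big(\frac{z_0}{\sin z_0}-1\Big).
\end{equation}

\begin{proposition}\label{prop:2.1}
One has $\Psi_t=\Psi_t^+-\Psi_t^-$, with positive operators $\Psi_t^\pm$ such that
$\tr\Psi_t^-\le\kappa$ and $\tr\Psi_t^+=1+\tr\Psi_t^-$.
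\end{proposition}

\begin{proof}
Conjugation by the multiplier $e^{itu}$ reduces the assertion to $t=0$. For real $z$ with $|z|<\pi$ there is the classical formula
\begin{equation}\label{eq:2.7}
\frac{z}{\sin z}=\int_{\mathbb R}\cosh(zy)\,\frac{\pi\,dy}{4\cosh^2(\pi y/2)} .
\end{equation}
Take $z=\delta(u-v)/2$ and write
$$\cosh(zy)=\cosh\frac{\delta yu}2\cosh\frac{\delta yv}2-\sinh\frac{\delta yu}2\sinh\frac{\delta yv}2 .$$
The two products are positive kernels of rank one. Their integrals define $\Psi_0^+$ and $\Psi_0^-$, and the difference of the traces is $\omega(0)=1$. By (\ref{eq:2.7}) one has $z/\sin z=1+\sum_{j\ge1}q_jz^{2j}$ with $q_j\ge0$. Since $\delta A/2\le z_0$,
$$\tr\Psi_0^-=\frac1A\int_{-A/2}^{A/2}\frac{\omega(2u)-1}2\,du
=\frac12\sum_{j\ge1}\frac{q_j(\delta A/2)^{2j}}{2j+1}\le\kappa.\qedhere$$
\end{proof}

The operator that we will study is
\begin{equation}\label{eq:2.8}
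Y=G-\frac1\delta\int_J\Psi_t\,dt .
\end{equation}
In view of (\ref{eq:2.5}), the term subtracted is what one would get from zeros on the line whose intervals of length $\delta$ cover $J$ exactly once.

\section{Results}\label{sec:3}
Throughout, $L$ satisfies (L1)--(L3). Nothing is assumed about the real parts of its zeros. Writing $|\cdot|$ for Lebesgue measure, we define
\begin{equation}\label{eq:3.1}
e(h)=\liminf_{T\to\infty}\,|E(T,h)|/T .
\end{equation}
If $e(h)>0$, then $\lambda_L\ge h$.

\begin{theorem}\label{the:3.1}
Suppose that $n_L=1$, as is the case for every unitary cuspidal automorphic representation of $GL(d)$ over $\mathbb Q$. Then
\begin{equation}\label{eq:3.2}
e\Big(1+\frac1{6d}\Big)\ge\frac1{300\,d},
\qquad\mbox{hence}\quad\lambda_L\ge1+\frac1{6d}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:3.2}
For the Riemann zeta function, the indices $n$ with $g_n>7/6$ have positive lower density.
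\end{corollary}

The constant $7/6$ lies beyond the limit $1.1286\ldots$ mentioned in Section \ref{sec:1}. The next theorem allows every value of $n_L$. It thus applies to the Dedekind zeta function of an arbitrary number field, and it also gives small gaps.

\begin{theorem}\label{the:3.3}
For $1\le h<1+1/(13d)$ one has
\begin{equation}\label{eq:3.3}
e(h)\ge\frac1{13d}-(h-1),\qquad\mbox{hence}\quad\lambda_L\ge1+\frac1{13d}.
\end{equation}
For $1-1/(13d)<\mu<1$ one has
\begin{equation}\label{eq:3.4}
\liminf_{T\to\infty}\frac1N\,\#\{n:\gamma_n\in J,\ g_n\le\mu\}\ge\frac1{13d}-(1-\mu).
\end{equation}
\end{theorem}

\smallskip\noindent{\scshape The underlying inequality.}
For real $a$ put
\begin{equation}\label{eq:3.5}
\begin{aligned}
m_1(a)&=a, & m_2(a)&=a^2+\tfrac13n_L,\\
m_3(a)&=a^3+n_La,\qquad & m_4(a)&=a^4+2n_La^2+\tfrac4{15}n_L^2 .
\end{aligned}
\end{equation}
For a real polynomial $P(y)=\sum_{k=1}^4p_ky^k$ without constant term we write $\langle P\rangle_a=\sum_{k=1}^4p_km_k(a)$. As usual $y_+=\max(y,0)$. Both theorems will be derived from

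\begin{proposition}\label{prop:3.4}
Let $1\le h<2d$ and $a=2d(1-1/h)$, and let $\kappa$ be given by $(\ref{eq:2.6})$. Suppose that $K\ge1+\kappa$ and that
\begin{equation}\label{eq:3.6}
P(y)\le\min(y_+,K)\qquad\mbox{for all real }y.
\end{equation}
Then
\begin{equation}\label{eq:3.7}
e(h)\ge\frac h{2d}\cdot\frac{\langle P\rangle_a-Ka}{K+\kappa}.
\end{equation}
\end{proposition}

In Sections \ref{sec:4} and \ref{sec:5} we use the primes to evaluate $\tr P(Y)$. In Section \ref{sec:6} we use the zeros to bound it from above.

\section{Representation of $Z(w)$ by prime powers}\label{sec:4}
We need a form of Landau's formula that is uniform in $w$; cf.\ Gonek \cite{Go93} for the case of $\zeta(s)$.

\begin{proposition}\label{prop:4.1}
There is a real function $r(t)=O(1)$ on $J$ such that, uniformly for $|w|\le A$,
\begin{equation}\label{eq:4.1}
Z(w)=\int_J\bigg\{\frac1\ell+r(t)-\frac1\pi\,{\rm Re}\sum_{n\le2X}\frac{b(n)}{n^{1/2+it}}\bigg\}e^{itw}dt+O(X^{1/2}T^\eps).
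\end{equation}
\end{proposition}

\begin{proof}
Let $c=1+\eps$, and integrate $(\Phi'/\Phi)(s)e^{(s-1/2)w}$ around the rectangle with vertical sides $\sigma=c$ and $\sigma=1-c$. The horizontal sides are taken at heights within one of $T$ and $2T$ where $\Phi'/\Phi\ll\log^2T$. They contribute $O(X^{c-1/2}\log^2T)$. With the same error we may return to the heights $T$ and $2T$, both in the vertical integrals and in the sum of the residues. By (L2),
$$\frac{\Phi'}{\Phi}(1-c+it)=-\overline{\frac{\Phi'}{\Phi}(c+it)} .$$
It follows that $Z(w)=H(w)+\overline{H(-w)}+O(X^{c-1/2}\log^2T)$, where
$$H(w)=\frac1{2\pi}\int_J\bigg\{\frac{\Gamma_L'}{\Gamma_L}(c+it)-\sum_n\frac{b(n)}{n^{c+it}}\bigg\}e^{(c-1/2+it)w}dt .$$

For $n>2X$ one has $\int_J(e^w/n)^{it}dt\ll1$, so that the term with index $n$ is $O(X^{c-1/2}|b(n)|n^{-c})$. In the other terms we move the segment of integration to $\sigma=1/2$. For $n\le2X$ the horizontal pieces contribute
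$$\ll|b(n)|n^{-1/2}(2X/n)^{c-1/2}\ll X^{c-1/2}|b(n)|n^{-c},$$
and for the gamma factor they contribute $O(X^{c-1/2}\log T)$. The series $\sum|b(n)|n^{-c}$ converges, hence all errors together are $O(X^{1/2}T^\eps)$. Finally, Stirling's formula gives $\pi^{-1}{\rm Re}\,(\Gamma_L'/\Gamma_L)(1/2+it)=1/\ell+O(1)$ on $J$.
\end{proof}

\section{The traces of the powers of $Y$}\label{sec:5}
The computation in this section is a variant of the diagonal evaluation of correlation sums in \cite{Mo73} and \cite{RS96}. Put
$$D(y)=\int_Je^{ity}dt,\qquad\mbox{so that}\quad|D(y)|\le\min(T,2/|y|).$$
For $2\le k\le4$ and $\nu=(\nu_1,\dots,\nu_k)\in\mathbb R^k$ we define
\begin{align*}
I(\nu)&=\frac1{(2\pi)^k}\int_{[-A/2,A/2]^k}\,\prod_{j=1}^kD(u_j-u_{j+1}-\nu_j)\,du\qquad(u_{k+1}=u_1),\\
V(\nu)&=\big(1-\diam\{0,\ \nu_1,\ \nu_1+\nu_2,\ \dots,\ \nu_1+\cdots+\nu_{k-1}\}\big)_+ .
\end{align*}

\begin{lemma}\label{lem:5.1}
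Let $\Sigma=\nu_1+\cdots+\nu_k$. Uniformly in $\nu$,
\begin{align}
I(\nu)&\ll(\log T)^k/|\Sigma| &&\mbox{if }\Sigma\ne0,\label{eq:5.1}\\
I(\nu)&=MV(\nu/A)+O(M^{1/2}) &&\mbox{if }\Sigma=0.\label{eq:5.2}
\end{align}
\end{lemma}

\begin{proof}
The arguments $y_j=u_j-u_{j+1}-\nu_j$ have sum $-\Sigma$. If $\Sigma\ne0$, one of the factors $D(y_j)$ is therefore at most $2k/|\Sigma|$ in absolute value. The other $k-1$ factors can be integrated in succession. Each gives $O(\log T)$, and the last variable gives $A$. This proves (\ref{eq:5.1}).

If $\Sigma=0$ we use $u_1,y_1,\dots,y_{k-1}$ as variables and integrate over $u_1$:
$$I(\nu)=\frac A{(2\pi)^k}\int_{y_1+\cdots+y_k=0}V\Big(\frac{\nu+y}A\Big)\prod_{j=1}^kD(y_j)\,dy_1\cdots dy_{k-1}.$$
Since $D*D=2\pi D$ and $D(0)=T$, replacement of the factor $V$ by $V(\nu/A)$ gives the main term. The change in $V$ is $\ll\min(1,|y|/A)\le(|y|/A)^{1/2}$, where $|y|=\max|y_j|$. After rescaling by $T$, the error is
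$$\ll(AT)^{1/2}\int_{y_1+\cdots+y_k=0}|y|^{1/2}\prod_{j=1}^k(1+|y_j|)^{-1}dy_1\cdots dy_{k-1}.$$
The last integral converges, because the region $2^i\le|y|<2^{i+1}$, $i\ge1$, contributes $O(2^{-i/2}i^{k-1})$.
\end{proof}

\begin{theorem}\label{the:5.2}
Let $a_\eta=(d/\eta)(1-1/h)$. For $k=1,2,3,4$,
\begin{equation}\label{eq:5.3}
\tr Y^k=\{m_k(a_\eta)+o(1)\}M .
\end{equation}
\end{theorem}

\begin{proof}
Observe that $1/\ell-1/\delta=a_\eta A/(2\pi)$. By Proposition \ref{prop:2.1} the operator $Y$ is of trace class, and
\begin{equation}\label{eq:5.4}
\tr Y=N-T/\delta=\{a_\eta+o(1)\}M .
\end{equation}

From now on let $2\le k\le4$. We introduce the frequencies $0$ and $\pm\log n$, where $n\le2X$ runs over the prime powers, with the coefficients
$$c_0=a_\eta,\qquad c_{\log n}=-\frac{b(n)}{A\sqrt n},\qquad c_{-\log n}=\overline{c_{\log n}} .$$
Summing over these frequencies, put
$$Y_0=\Op\Big[\frac A{2\pi}\sum_\nu c_\nu D(w-\nu)\Big].$$
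One has $Y=\Op[Z-\omega D/\delta]$, and $\{\omega(w)-1\}D(w)/\delta\ll\delta|w|\ll1$. Proposition \ref{prop:4.1} thus shows that
$$Y-Y_0=\int_Jr(t)\Pi_t\,dt+\Op[F],\qquad\sup|F|\ll X^{1/2}T^\eps .$$
The integral has trace norm $O(T)$ and operator norm $O(1/A)$. To the second term we apply (\ref{eq:2.3}), noting that $X^2=T^{2\eta}$ with $2\eta<1$. The result is
\begin{equation}\label{eq:5.5}
\|Y-Y_0\|_k=o(M^{1/k}).
\end{equation}
It suffices to prove (\ref{eq:5.3}) for $Y_0$. Indeed, one then has $\|Y_0\|_k\ll M^{1/k}$ for $k=2,4$, hence also for $k=3$, and H\"older's inequality for Schatten norms gives $\tr Y^k-\tr Y_0^k=o(M)$. Now
\begin{equation}\label{eq:5.6}
\tr Y_0^k=\sum_{\nu_1,\dots,\nu_k}c_{\nu_1}\cdots c_{\nu_k}I(\nu).
\end{equation}

\smallskip
(i) {\it The terms with $\Sigma\ne0$.} Let $B(1)=1$ and $B(n)=|b(n)|/\sqrt n$ for $n\ge2$. Denote by $f_j$ the $j$-fold Dirichlet convolution of the restriction of $B$ to $n\le2X$; here $f_0$ is the unit for convolution. By (\ref{eq:1.2}), Cauchy's inequality and the divisor bound,
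\begin{equation}\label{eq:5.7}
\sum_Uf_j(U)\ll X^{j/2}T^\eps,\qquad\sum_Uf_j(U)^2\ll T^\eps\qquad(0\le j\le4).
\end{equation}
In view of (\ref{eq:5.1}) we have to estimate the sums
$$\sum_{U\ne U'}\frac{f_j(U)f_{k-j}(U')}{|\log(U/U')|},\qquad0\le j\le k.$$
The pairs with $U/U'\notin[1/2,2]$ contribute $O(X^2T^\eps)$. One of the numbers $j$, $k-j$ is at most $2$, so that the other pairs have $U,U'\le8X^2$. For them $1/|\log(U/U')|\ll X^2/|U-U'|$. Using $2f_jf_{k-j}\le f_j^2+f_{k-j}^2$ and (\ref{eq:5.7}), we again get $O(X^2T^\eps)$. Hence the terms with $\Sigma\ne0$ contribute $o(M)$ to (\ref{eq:5.6}).

\smallskip
(ii) {\it The terms with $\Sigma=0$.} By (\ref{eq:5.7}) their coefficients have absolute sum $O(T^\eps)$. Thus (\ref{eq:5.2}) gives
\begin{equation}\label{eq:5.8}
\frac{\tr Y_0^k}M=\sum_{\Sigma=0}c_{\nu_1}\cdots c_{\nu_k}V(\nu/A)+o(1).
\end{equation}
Group the nonzero $\nu_j$ according to the prime to which they belong. By unique factorization each group has sum zero, so that it has at least two members. By (L1) we have $B(n)\ll n^{-\eps_0}$ for some $\eps_0>0$. H\"older's inequality and (\ref{eq:1.2}) now give
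$$\sum_p\Big(\sum_{j\ge1}B(p^j)\Big)^3\ll\sum_nB(n)^3n^{\eps_0/2}\ll\sum_nB(n)^2n^{-\eps_0/2}<\infty .$$
The corresponding sum of fourth powers is then finite too. The terms with three or four frequencies from one prime therefore contribute $O(A^{-3})$. Up to this error, (\ref{eq:5.8}) is obtained by setting some of the $\nu_j$ equal to zero, dividing the others into pairs of opposite frequencies, and summing freely over each pair.

By (\ref{eq:1.2}), the measure with masses $|c_\nu|^2$ at the points $\nu/A\ne0$ converges weakly to $n_L|x|\,dx$ on $[-1,1]$. Zero frequencies do not affect $V$. A single pair thus gives the factor
$$n_L\int_{-1}^1|x|(1-|x|)\,dx=\frac{n_L}3 .$$
Each of the patterns $(x,-x,y,-y)$ and $(x,y,-y,-x)$ gives $n_L^2$ times
$$\iint|xy|\,(1-\diam\{0,x,y\})_+\,dx\,dy=\int_0^1\Big(\int_0^1|u-v|\,dv\Big)^2du=\frac7{60},$$
while the pattern $(x,y,-x,-y)$ gives $n_L^2$ times
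$$\iint|xy|\,(1-|x|-|y|)_+\,dx\,dy=\frac1{30}.$$
The three patterns together give $4n_L^2/15$. Every zero frequency contributes a factor $a_\eta$, and a single pair can be placed in $\binom k2$ ways. This leads to the expressions (\ref{eq:3.5}).
\end{proof}

\section{An upper bound for the positive eigenvalues of $Y$}\label{sec:6}
The following inequality uses no property of the zeros except their symmetry in the critical line.

\begin{theorem}\label{the:6.1}
Let $y_1\ge y_2\ge\cdots$ be the positive eigenvalues of $Y$, and let $K\ge1+\kappa$. Then
\begin{equation}\label{eq:6.1}
\sum_j\min(y_j,K)\le K\Big(N-\frac T\delta\Big)+(K+\kappa)\Big(\frac{|E(T,h)|}\delta+1\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $q$ be the number of zeros with $\gamma\in J$ and $\beta>1/2$. Let $\mathcal S$ be the multiset of the ordinates of the zeros with $\gamma\in J$ and $\beta\ge1/2$. It has $N-q$ members, and every ordinate in $J$ occurs in it.

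A zero on the line contributes $\Pi_\gamma$ to $G$. A pair $1/2\pm x+i\gamma$ contributes the kernel
$$2e^{i\gamma(u-v)}\{\cosh xu\,\cosh xv-\sinh xu\,\sinh xv\},$$
which is a difference of two positive kernels of rank one. We drop the negative part, and for each pair we add the positive operator $\Pi_\gamma$. This gives
\begin{equation}\label{eq:6.2}
G\le\sum_{\gamma\in\mathcal S}\Pi_\gamma+R,\qquad{\rm rank}\,R\le q.
\end{equation}

Let $\chi(t)$ be the number of $\gamma\in\mathcal S$ with $|t-\gamma|\le\delta/2$, and put $E'=\{t\in J:\chi(t)=0\}$. This set can differ from $E(T,h)$ only within $\delta/2$ of the end points of $J$, so that $|E'|\le|E(T,h)|+\delta$. Because $\chi$ takes nonnegative integer values,
$$\chi-1_J=\chi^*-1_{E'},\qquad\mbox{where}\quad\chi^*=(\chi-1_J)_+ .$$
Integration gives
\begin{equation}\label{eq:6.3}
W:=\frac1\delta\int_{\mathbb R}\chi^*(t)\,dt=N-q-\frac T\delta+\frac{|E'|}\delta\ge0 .
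\end{equation}
We now insert (\ref{eq:2.5}) in (\ref{eq:6.2}) and apply Proposition \ref{prop:2.1}:
$$Y\le\frac1\delta\int_{\mathbb R}\{\chi(t)-1_J(t)\}\Psi_t\,dt+R\le C+R,$$
where
$$C=\frac1\delta\int_{\mathbb R}\chi^*(t)\Psi_t^+dt+\frac1\delta\int_{E'}\Psi_t^-dt .$$
The operator $C$ is positive, and $\tr C\le(1+\kappa)W+\kappa|E'|/\delta$.

The quadratic form of $R$ vanishes on a subspace of codimension at most $q$. By the min-max principle, $y_{q+j}$ is therefore at most the $j$-th eigenvalue of $C$. For each of the first $q$ eigenvalues we use the bound $\min(y_j,K)\le K$. Thus
$$\sum_j\min(y_j,K)\le Kq+\tr C\le K(q+W)+\kappa|E'|/\delta .$$
By (\ref{eq:6.3}) the unknown number $q$ drops out of the sum $q+W$, and (\ref{eq:6.1}) follows.
\end{proof}

\section{Proofs of the results in Section \ref{sec:3}}\label{sec:7}
\begin{proof}[Proof of Proposition \ref{prop:3.4}]
Since $P(0)=0$ and $Y$ is of trace class, $\tr P(Y)$ is the sum of the values of $P$ at the eigenvalues of $Y$. By (\ref{eq:3.6}) it does not exceed the left-hand side of (\ref{eq:6.1}). Divide by $M$, and use Theorem \ref{the:5.2}, formula (\ref{eq:5.4}) and the relation $T/(\delta M)=d/(h\eta)$. On taking the lower limit as $T\to\infty$ we find that
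$$\langle P\rangle_{a_\eta}\le Ka_\eta+(K+\kappa)\,\frac d{h\eta}\,e(h).$$
The quantities $K$, $\kappa$ and $e(h)$ do not depend on $\eta$. Letting $\eta\nearrow1/2$ we obtain (\ref{eq:3.7}).
\end{proof}

\noindent{\scshape Choice of the polynomial.}
Let $S(\tau)=\tau^2(3-2\tau)$. Then $S(\tau)\ge0$ for $\tau\le3/2$, and $1-S(\tau)=(1-\tau)^2(1+2\tau)\ge0$ for $\tau\ge0$. For $0<\tau_0<1$ and $r>0$ it follows that
\begin{align}\label{eq:7.1}
P(y)&=y\,S(\tau_0+ry)\\
&=S(\tau_0)y+6\tau_0(1-\tau_0)ry^2+(3-6\tau_0)r^2y^3-2r^3y^4\notag
\end{align}
satisfies $P(y)\le y_+$ on $\mathbb R$. Its maximum is $1/r$ times the maximum of $(\tau-\tau_0)S(\tau)$. The latter function has derivative $-\tau\{8\tau^2-(9+6\tau_0)\tau+6\tau_0\}$. For $\tau_0=3/5$ its maximum is $0.5184$, attained at $\tau=6/5$. For $\tau_0=1/2$ its maximum is $(9+6\sqrt3)/32<0.6061$, attained at $\tau=(3+\sqrt3)/4$.

Hence (\ref{eq:3.6}) holds in each row of Table \ref{table:1}. The bounds for $\kappa$ come from (\ref{eq:2.6}), and in each row $K\ge1+\kappa$.

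\begin{table}[ht]
\begin{tabular}{llllllll}
row & $d$ & $h$ & $z_0\le$ & $\kappa\le$ & $\tau_0$ & $r$ & $K$\\[3pt]
1 & $1$ & $7/6$ & $7\pi/12$ & $0.150$ & $3/5$ & $0.45$ & $1.152$\\
2 & $\ge2$ & $1+1/(6d)$ & $13\pi/48$ & $0.022$ & $3/5$ & $0.5$ & $1.0368$\\
3 & $\ge1$ & $1$ & $\pi/2$ & $0.096$ & $1/2$ & $0.55$ & $1.102$\\[3pt]
\end{tabular}
\caption{Parameters for Proposition \ref{prop:3.4}}\label{table:1}
\end{table}

\begin{proof}[Proof of Theorem \ref{the:3.1}]
Here $n_L=1$ and $h=1+1/(6d)$, so that $a=2d/(6d+1)$. For $d=1$ we use row 1. By (\ref{eq:7.1}) and (\ref{eq:3.5}),
\begin{align*}
P(y)&=0.648\,y+0.648\,y^2-0.1215\,y^3-0.18225\,y^4,\\
\langle P\rangle_a-Ka&=0.1674-0.6255\,a+0.2835\,a^2-0.1215\,a^3-0.18225\,a^4 .
\end{align*}
At $a=2/7$ the last expression exceeds $0.0077$. Thus by (\ref{eq:3.7}),
$$e(7/6)\ge\frac7{12}\cdot\frac{0.0077}{1.302}>\frac1{300}.$$
For $d\ge2$ we use row 2, which gives
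\begin{align*}
P(y)&=0.648\,y+0.72\,y^2-0.15\,y^3-0.25\,y^4,\\
\langle P\rangle_a-Ka&=\tfrac{13}{75}-0.5388\,a+0.22\,a^2-0.15\,a^3-0.25\,a^4 .
\end{align*}
This function of $a$ decreases on $[0,1/3]$, and at $a=1/3$ it exceeds $0.0095$. Since our $a$ is less than $1/3$,
$$e(h)\ge\frac1{2d}\cdot\frac{0.0095}{1.0588}>\frac1{300\,d}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3.2}]
For $\zeta(s)$ one has the unconditional estimate
\begin{equation}\label{eq:7.2}
\sum_{\gamma_n\le2T}(\gamma_{n+1}-\gamma_n)^2\ll T/\log T;
\end{equation}
see \cite[\S\S9.25--9.26]{Ti86} and \cite[\S2.1]{STT22}. The set $E(T,7/6)$ has measure $\gg T$, and it is covered by the gaps longer than $7\ell/6$ that meet $J$. By Cauchy's inequality and (\ref{eq:7.2}), the number of these gaps is $\gg T\log T$. With at most one exception they have $\gamma_n\in J$, and then $g_n>7/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:3.3}]
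We first take $h=1$, so that $a=0$. Row 3 gives the polynomial $P(y)=0.5\,y+0.825\,y^2-0.33275\,y^4$. Because $n_L\ge1$, the polynomial $P_1(y)=P(y/\sqrt{n_L})$ also satisfies (\ref{eq:3.6}), and
$$\langle P_1\rangle_0=\tfrac13\cdot0.825-\tfrac4{15}\cdot0.33275>0.186 .$$
Proposition \ref{prop:3.4} now shows that
\begin{equation}\label{eq:7.3}
e(1)\ge\frac1{2d}\cdot\frac{0.186}{1.198}>\frac1{13d}.
\end{equation}
The set $E(T,1)$ consists of at most $N+1$ intervals. In the passage to $E(T,h)$ each of them loses length at most $(h-1)\ell$. Since $N\ell\sim T$, this proves (\ref{eq:3.3}).

For (\ref{eq:3.4}), consider the union of the $N$ intervals of length $\ell$ centered at the ordinates in $J$. It does not meet $E(T,1)$, so that its measure is at most $T-|E(T,1)|+\ell$. On the other hand, this measure equals
$$N\ell-\sum\{\ell-(\gamma_{n+1}-\gamma_n)\}_+,$$
where the sum extends over consecutive ordinates in $J$. As $\log\gamma_n\sim\log T$, we conclude that
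$$\sum_{\gamma_n\in J}(1-g_n)_+\ge\{e(1)-o(1)\}N .$$
A term on the left is at most $1-\mu$ if $g_n>\mu$, and at most $1$ otherwise. Hence (\ref{eq:3.4}) follows from (\ref{eq:7.3}).
\end{proof}

\begin{remark}\label{rem:7.1}
For general $L$ the large gaps are shown to cover a positive proportion of $J$. We have not shown that they form a positive proportion of all gaps; that would follow from an analog of (\ref{eq:7.2}). The factor $1/d$ in the results comes from the restriction $X^2<T$ in the fourth moment. For $\zeta(s)$ our constant remains far below the values known under RH.
\end{remark}

\end{document}
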